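\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{The Chern--Lashof conjecture in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the infimum of the total absolute curvature in every regular homotopy
class of immersions of a closed manifold into Euclidean space. It is the Morse
number of the manifold, except for orientable hypersurfaces of odd dimension,
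where it is the larger of the Morse number and twice the absolute value of the
normal degree. Sharpe solved this problem in dimensions greater than five, and
our result settles the dimensions three, four and five. We also decide exactly
which Morse functions are height functions in a given class, and obtain the
corresponding infima for the total curvature of each index.
\end{abstract}

\section{Introduction}

How much a closed manifold has to bend in order to fit into Euclidean space is a
classical question of submanifold theory. A natural measure of bending for an
immersion $f\colon M^n\to\R^N$ is its \emph{total absolute curvature}
$$
\tau(f)=\frac{1}{\Vol(\Sp^{N-1})}\int_{UN_f}|\det A_\xi|\ d\Sigma,
$$
where $UN_f$ is the unit normal bundle, $d\Sigma$ is its volume element and
$A_\xi$ is the shape operator in the direction $\xi$.

Chern and Lashof \cite{CL1,CL2} showed that $\tau(f)$ is the average number of
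critical points of the height functions of $f$. Hence it is at least the
\emph{Morse number} $\mu(M)$, the least number of critical points of a Morse
function on $M^n$. Kuiper \cite{Ku1,Ku2} and Wilson \cite{Wi} proved that this
bound is optimal if the codimension is free: one adds a Morse function as a new
coordinate and shrinks all the other coordinates. This construction leaves the
ambient space. If the ambient space is fixed, the immersions fall into regular
homotopy classes, and one is led to the following problem.

\begin{question}
Given an immersion $f\colon M^n\to\R^N$ of a closed manifold, what is the value of
$$
\tau[f]=\inf\{\tau(g)\ :\ g\ \text{is regularly homotopic to}\ f\}\,?
$$
\end{question}

The assertion that $\tau[f]$ is governed by the Morse number goes under the name
of the Chern--Lashof conjecture. Sharpe \cite{Sh2} proved it for $n>5$, by
expressing $\tau[f]$ in terms of $\mu(M)$ and the normal degree; see \cite{Sh1}
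for the analogous problem for embeddings. The relation between total curvature and
regular homotopy of surfaces was studied by Pinkall \cite{Pi} and Ekholm \cite{Ek}.
As far as we know, the dimensions $3$, $4$ and $5$ have remained open.

We answer the question by an argument that does not depend on the dimension. In
what follows, $M^n$ is a smooth closed connected manifold of dimension $n\geq2$,
orientable or not, and $N>n$. For an immersion $f\colon M^n\to\R^N$ we put
$$
\delta(f)=
\begin{cases}
|\deg\nu| & \text{if $N=n+1$, $n$ is odd and $M^n$ is orientable},\\
0 & \text{otherwise},
\end{cases}
$$
where $\nu\colon M^n\to\Sp^n$ is the Gauss map. This integer is independent of the
choices of orientation and unit normal, and is invariant under regular homotopy.

\begin{theorem}\label{main}
Every immersion $f\colon M^n\to\R^N$ satisfies
$$
\tau[f]=\max\{\mu(M),\,2\delta(f)\}.
$$
\end{theorem}

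The term $2\delta(f)$ cannot be dropped, and the infimum need not be attained.
Indeed, by Smale's theorem \cite{Sm}, the regular homotopy classes of immersions of
$\Sp^3$ into $\R^4$ correspond to the elements of $\pi_3(SO(4))=\Z\oplus\Z$, and
each integer $d$ is the normal degree of infinitely many of them. For these classes
Theorem \ref{main} gives $\tau[f]=2\max\{1,|d|\}$. In particular, $\tau[f]=2$ for
infinitely many classes. On the other hand, an immersion with $\tau=2$ is a convex
embedding \cite{CL1}, and by Cerf's theorem \cite{Ce} such embeddings lie in only
two classes.

If all classes are allowed, the normal degree disappears from the answer. Thus the
result of Kuiper and Wilson needs no extra codimension.

\begin{corollary}\label{fixed}
If $M^n$ can be immersed into $\R^N$, then the infimum of $\tau$ over all
immersions of $M^n$ into $\R^N$ is $\mu(M)$.
\end{corollary}

In dimension three the answer is a familiar invariant.

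\begin{corollary}\label{three}
If $M^3$ has Heegaard genus $\gamma$, then every immersion $f\colon M^3\to\R^N$
satisfies $\tau[f]=2\max\{\gamma+1,\delta(f)\}$.
\end{corollary}

We never cancel critical points, and this is why low dimensions cause no
difficulty. Instead, we fix a Morse function $h$ from the start and construct the
remaining coordinates. Let $\mu_i(h)$ be the number of critical points of $h$ of
index $i$, and let $\mu(h)=\sum_i\mu_i(h)$. Theorem \ref{main} is deduced from the
following stronger statement.

\begin{theorem}\label{height}
Let $f\colon M^n\to\R^N$ be an immersion and let $h$ be a Morse function on $M^n$.
Then $h$ is the last coordinate of an immersion regularly homotopic to $f$ if and
only if $\mu(h)\geq2\delta(f)$.
\end{theorem}

Theorem \ref{height} also controls Kuiper's \emph{total curvature of index $i$},
which is the average $\tau_i(f)$ of $\mu_i$ over the height functions of $f$.

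\begin{theorem}\label{index}
Let $f\colon M^n\to\R^N$ be an immersion and let $a_0,\dots,a_n\geq0$. Then
$$
\inf_g\ \sum_{i=0}^na_i\tau_i(g)=
\inf_h\ \sum_{i=0}^na_i\,\frac{\mu_i(h)+\mu_{n-i}(h)}{2},
$$
where $g$ runs over the immersions regularly homotopic to $f$, and $h$ runs over
the Morse functions on $M^n$ with $\mu(h)\geq2\delta(f)$.
\end{theorem}

\begin{remark}
The realization of functions on surfaces as height functions in $\R^3$ was studied
by Burlet and Haab \cite{BH} and by Kudryavtseva \cite{Kud}. Saeki and Takase
\cite{ST} considered the lifting of special generic maps, which include Morse
functions with two critical points, to codimension one immersions. Our construction
relies on Gromov's convex integration \cite{Gr}. The passage from one height
function to the total curvature is the stretching argument of Kuiper and Wilson.
\end{remark}

\section{Topological auxiliary results}

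We use three classical theorems. The first is Hopf's theorem
\cite[Chapter 5]{Hi2}: a map $M^n\to\Sp^n$ is null-homotopic if and only if its
degree vanishes, where the degree is taken modulo $2$ when $M^n$ is not orientable.

By a \emph{monomorphism} we mean a map $TM\to\R^N$ that is linear and injective on
each tangent space. The second result is the Smale--Hirsch theorem \cite{Sm,Hi1}.
For $N>n$, it states that every monomorphism is homotopic through monomorphisms to
the differential of an immersion, and that two immersions are regularly homotopic
if their differentials are homotopic through monomorphisms.

To state the third, we write the elements of the jet space $J^1(V,\R^m)$ of a
manifold $V$ as triples $(x,y,L)$, where $L\colon T_xV\to\R^m$ is linear. Such a
triple and a hyperplane $T\subset T_xV$ determine the affine space
\begin{equation}\label{principal}
P=\{(x,y,L')\ :\ L'|_T=L|_T\}.
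\end{equation}
A subset $\mathcal R\subset J^1(V,\R^m)$ is \emph{ample} if, for every such $P$,
either $P\cap\mathcal R$ is empty or each of its path components has convex hull
$P$. The next lemma is Gromov's $h$-principle in its relative form; see
\cite[Section 2.4.3]{Gr} or \cite[Theorem 18.4.1]{EM}.

\begin{lemma}\label{gromov}
Let $V$ be a compact manifold with boundary and let
$\mathcal R\subset J^1(V,\R^m)$ be open and ample. Suppose that a section of
$\mathcal R\to V$ coincides near $\partial V$ with the $1$-jet of a smooth map.
Then it is homotopic to the $1$-jet of a smooth map $V\to\R^m$, through sections
of $\mathcal R$ that stay fixed near $\partial V$.
\end{lemma}

For the rest of this section we fix an immersion $f\colon M^n\to\R^N$ and a Morse
function $h$ on $M^n$, with critical set $C$. Gradients and Hessians refer to the
metric induced by $f$. We call a smooth normal vector field $\xi$ along $f$
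\emph{admissible} if it has unit length at each point of $C$. It may vanish
elsewhere, so its values on the finite set $C$ can be any unit normal vectors. For
an admissible $\xi$, the vector field
$$
s_\xi=df(\grad h)+\xi
$$
has no zeros, and hence defines a map
$$
\sigma_\xi=s_\xi/\Vert s_\xi\Vert\colon M^n\to\Sp^{N-1}.
$$

\begin{lemma}\label{degree}
There is an admissible $\xi$ such that $\sigma_\xi$ is null-homotopic if and only
if $\mu(h)\geq2\delta(f)$.
\end{lemma}

\begin{proof}
If $N\geq n+2$, then $\delta(f)=0$ and every map $M^n\to\Sp^{N-1}$ is
null-homotopic. So let $N=n+1$.

Given admissible fields $\xi$ and $\eta$, define
$S\colon[0,1]\times M^n\to\R^{n+1}$ by
$$
S(t,\cdot)=df(\grad h)+(1-t)\xi+t\eta.
$$
The zeros of $S$ are the points $(1/2,p)$ with $p\in C$ and $\xi(p)=-\eta(p)$. At
such a point the normal field $\xi+\eta$ vanishes, so its derivative is normal.
Therefore
\begin{equation}\label{dS}
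dS(\partial_t)=2\eta(p),\qquad
dS(X)\equiv df\big(\Hess h(X)\big)\mod\eta(p)
\end{equation}
for all $X\in T_pM$. Since $h$ is a Morse function, all zeros of $S$ are
nondegenerate.

Suppose first that $M^n$ is not orientable, so that $\delta(f)=0$. Choose $\xi$ and
$\eta$ that are opposite at exactly one point of $C$. Then $S$ has a single zero,
and so $\sigma_\xi$ and $\sigma_\eta$ have different degrees modulo $2$. By Hopf's
theorem, one of them is null-homotopic.

Suppose now that $M^n$ is orientable, with unit normal field $\nu$. We call a basis
$X_1,\dots,X_n$ positive if $\nu,df(X_1),\dots,df(X_n)$ is a positive basis of
$\R^{n+1}$, and we set $d=\deg\nu$. Take $\eta=\nu$. By (\ref{dS}), the zero
$(1/2,p)$ has sign $(-1)^{\ind p}$. The sum of these signs is
$\deg\sigma_\nu-\deg\sigma_\xi$. Moreover, $\sigma_\nu$ is homotopic to $\nu$,
because $\langle\sigma_\nu,\nu\rangle>0$. It follows that
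\begin{equation}\label{deg}
\deg\sigma_\xi=d-\sum_{p\in C,\ \xi(p)=-\nu(p)}(-1)^{\ind p}.
\end{equation}
Let $a$ and $b$ be the numbers of critical points of even and of odd index,
respectively. As $\xi$ varies, the sum in (\ref{deg}) takes precisely the integer
values in $[-b,a]$. By Hopf's theorem, some $\sigma_\xi$ is null-homotopic if and
only if
\begin{equation}\label{range}
-b\leq d\leq a.
\end{equation}
To evaluate this condition, we apply (\ref{deg}) to $\xi=-\nu$. Since
$\sigma_{-\nu}$ is homotopic to $-\nu$, we find
$$
(-1)^{n+1}d=d-(a-b).
$$
If $n$ is even, then $\delta(f)=0$ and $d=(a-b)/2$, so (\ref{range}) always holds.
If $n$ is odd, then $a=b=\mu(h)/2$, and (\ref{range}) says that
$\mu(h)\geq2|d|=2\delta(f)$.
\end{proof}

\begin{lemma}\label{formal}
If $\sigma_\xi$ is null-homotopic for some admissible $\xi$, then $df$ is homotopic
through monomorphisms to a monomorphism of the form $(L,dh)$, where
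$L\colon TM\to\R^{N-1}$.
\end{lemma}

\begin{proof}
Let $\sigma_t$, $0\leq t\leq1$, be a smooth homotopy from $\sigma_\xi$ to the
constant map with value $e_N=(0,\dots,0,1)$. We regard $\sigma_t$ as a column
vector and solve, at each point of $M^n$, the linear equation
$$
\dot R_t=(\dot\sigma_t\sigma_t^{\top}-\sigma_t\dot\sigma_t^{\top})R_t,
\qquad R_0=I.
$$
The coefficient matrix is skew-symmetric and maps $\sigma_t$ to $\dot\sigma_t$.
Hence $R_t$ takes values in $SO(N)$ and $R_t\sigma_\xi=\sigma_t$. Thus
$R_t\circ df$ is a homotopy of monomorphisms. The last component of $R_1\circ df$ is
$$
\langle R_1df(X),e_N\rangle=\langle df(X),\sigma_\xi\rangle
=\frac{dh(X)}{\Vert s_\xi\Vert}.
$$
Multiplying this component by the positive functions $1-t+t\Vert s_\xi\Vert$,
$0\leq t\leq1$, gives a further homotopy of monomorphisms. At its end the last
component is $dh$.
\end{proof}

We now turn such a monomorphism into the differential of an immersion, without
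changing its last component.

\begin{proposition}\label{integrate}
Let $(L,dh)\colon TM\to\R^{N-1}\times\R$ be a monomorphism. Then there is a smooth
map $u\colon M^n\to\R^{N-1}$ such that $(u,h)$ is an immersion whose differential
is homotopic to $(L,dh)$ through monomorphisms.
\end{proposition}

\begin{proof}
Put $m=N-1\geq n$ and consider the open set
$$
\mathcal R=\{(x,y,L')\in J^1(M,\R^m)\ :\ (L',dh_x)\ \text{is injective}\}.
$$
Equivalently, the condition is that $L'$ be injective on $\ker dh_x$.

We first show that $\mathcal R$ is ample over $M^n\smallsetminus C$. Let
$x\notin C$, so that $K=\ker dh_x$ is a hyperplane, and let $P$ be an affine space
of the form (\ref{principal}) over $x$, associated with a hyperplane $T$. If $T=K$,
then $P\cap\mathcal R$ is either empty or equal to $P$. If $T\neq K$, choose
$X\in K\smallsetminus T$. Then
$$
T_xM=T\oplus\R X,\qquad K=(K\cap T)\oplus\R X,
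$$
and $L'\mapsto L'(X)$ identifies $P$ with $\R^m$. All elements of $P$ have the same
restriction to $K\cap T$. If this restriction is not injective, then
$P\cap\mathcal R$ is empty. If it is injective, then $P\cap\mathcal R$ corresponds
to the complement of its image, which is a linear subspace of codimension
$m-(n-2)\geq2$. This complement is path connected and has convex hull $\R^m$.
Ampleness follows.

Over $C$ the set $\mathcal R$ is not ample when $m=n$, so we deal with the critical
points directly. At $p\in C$ we have $dh_p=0$, and hence $L_p$ is injective. Choose
a smooth map $u_0\colon M^n\to\R^m$ with $(du_0)_p=L_p$ for every $p\in C$. By
continuity, there is a neighborhood $U$ of $C$ such that $(1-t)L_x+t(du_0)_x$ is
injective for all $x\in U$ and $0\leq t\leq1$. Take pairwise disjoint closed discs
$D_p\subset U$ centered at the points $p\in C$, and a smooth function
$\chi\colon M^n\to[0,1]$ that is supported in $U$ and equals $1$ near these discs.
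Then
$$
x\longmapsto\big(x,\ u_0(x),\ (1-t\chi(x))L_x+t\chi(x)(du_0)_x\big),
\qquad 0\leq t\leq1,
$$
is a homotopy of sections of $\mathcal R$. At $t=1$ it coincides with the $1$-jet
of $u_0$ near the discs.

We apply Lemma \ref{gromov} to this last section over
$V=M^n\smallsetminus\bigcup_p\operatorname{int}D_p$. The resulting homotopy is
fixed near $\partial V$, so it extends over the discs by the $1$-jet of $u_0$.
Altogether we obtain a homotopy of sections of $\mathcal R$ over $M^n$ from
$x\mapsto(x,u_0(x),L_x)$ to the $1$-jet of a smooth map $u$. If $L^t$ denotes the
linear part of this homotopy, then $(L^t,dh)$ is a homotopy of monomorphisms from
$(L,dh)$ to $(du,dh)$.
\end{proof}

\section{The proofs}

Let $g\colon M^n\to\R^N$ be an immersion. For $v\in\R^N$ we write
$g_v=\langle g,v\rangle$. For almost every unit vector $v$, the height function
$g_v$ is a Morse function. If $dv$ is the rotation invariant probability measure
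on $\Sp^{N-1}$, then (see \cite{CL2,Ku2})
\begin{equation}\label{average}
\tau_i(g)=\int_{\Sp^{N-1}}\mu_i(g_v)\ dv,\qquad
\tau(g)=\sum_{i=0}^n\tau_i(g).
\end{equation}
In particular, the functions $v\mapsto\mu_i(g_v)$ are integrable. Since
$\mu_i(g_{-v})=\mu_{n-i}(g_v)$, we also have
\begin{equation}\label{symmetric}
\tau_i(g)=\int_{\Sp^{N-1}}\frac{\mu_i(g_v)+\mu_{n-i}(g_v)}{2}\ dv.
\end{equation}

We need the stretching argument of \cite{Ku1,Wi} for each index separately, and
include its proof.

\begin{lemma}\label{stretch}
Let $g=(u,h)\colon M^n\to\R^{N-1}\times\R$ be an immersion such that $h$ is a Morse
function. Then the immersions $g^t=(tu,h)$, $0<t\leq1$, satisfy
$$
\lim_{t\to0}\tau_i(g^t)=\frac{\mu_i(h)+\mu_{n-i}(h)}{2},\qquad 0\leq i\leq n.
$$
\end{lemma}

\begin{proof}
Let $\Lambda_t=\operatorname{diag}(t,\dots,t,1)$, and let $m_t$ be the image of
the measure $dv$ under the diffeomorphism
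$v\mapsto\Lambda_tv/\Vert\Lambda_tv\Vert$ of $\Sp^{N-1}$. Since
$(g^t)_v=g_{\Lambda_tv}$, formula (\ref{average}) gives
\begin{equation}\label{push}
\tau_i(g^t)=\int_{\Sp^{N-1}}\mu_i(g_w)\ dm_t(w).
\end{equation}
Write $w=(w',w_N)\in\R^{N-1}\times\R$. The density of $m_t$ with respect to $dw$
is the Jacobian of $w\mapsto\Lambda_t^{-1}w/\Vert\Lambda_t^{-1}w\Vert$, namely
\begin{equation}\label{density}
\frac{\det\Lambda_t^{-1}}{\Vert\Lambda_t^{-1}w\Vert^N}
=\frac{t}{\big(\Vert w'\Vert^2+t^2w_N^2\big)^{N/2}}.
\end{equation}

A function that is sufficiently $C^2$-close to a Morse function on $M^n$ is again a
Morse function, with the same number of critical points of each index. Hence there
is $r\in(0,1)$ such that $\mu_i(g_w)=\mu_i(h)$ on $U_+$ and
$\mu_i(g_w)=\mu_{n-i}(h)$ on $U_-$, where
$$
U_\pm=\{w\in\Sp^{N-1}\ :\ \Vert w'\Vert<r,\ \pm w_N>0\}.
$$
Outside $U_+\cup U_-$ the density (\ref{density}) is at most $tr^{-N}$. So this
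part of the sphere has $m_t$-measure at most $tr^{-N}$, and it contributes at most
$tr^{-N}\tau_i(g)$ to (\ref{push}). By symmetry $m_t(U_+)=m_t(U_-)$, and therefore
both tend to $1/2$. Letting $t\to0$ in (\ref{push}) proves the lemma.
\end{proof}

\noindent\emph{Proof of Theorem \ref{height}:}
Let $g$ be regularly homotopic to $f$, and suppose that $g_v$ is a Morse function
for a unit vector $v$. The tangential component of $v$ along $g$ is
$dg(\grad g_v)$, where the gradient refers to the metric induced by $g$. Hence the
normal component $\xi$ of $v$ is admissible for the pair $(g,g_v)$, and
$\sigma_\xi$ is the constant map $v$. Lemma \ref{degree} yields
\begin{equation}\label{lower}
\mu(g_v)\geq2\delta(g)=2\delta(f).
\end{equation}
Taking $v=e_N$ shows that the condition in the theorem is necessary.

Conversely, let $\mu(h)\geq2\delta(f)$. By Lemmas \ref{degree} and \ref{formal},
$df$ is homotopic through monomorphisms to some $(L,dh)$. By Proposition
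\ref{integrate}, the latter is homotopic through monomorphisms to the differential
of an immersion $(u,h)$. The Smale--Hirsch theorem now shows that $(u,h)$ is
regularly homotopic to $f$. \qed

\medskip

\noindent\emph{Proof of Theorem \ref{index}:}
Let $g$ be regularly homotopic to $f$. By (\ref{lower}), almost every $g_v$ is one
of the functions over which the infimum on the right hand side is taken. In view of
(\ref{symmetric}), the sum $\sum_ia_i\tau_i(g)$ is not smaller than that infimum.

For the opposite inequality, let $h$ be a Morse function with
$\mu(h)\geq2\delta(f)$. Theorem \ref{height} provides an immersion $(u,h)$ that is
regularly homotopic to $f$. The immersions $g^t=(tu,h)$, $0<t\leq1$, lie in the
same class, and Lemma \ref{stretch} gives
$$
\lim_{t\to0}\sum_{i=0}^na_i\tau_i(g^t)
=\sum_{i=0}^na_i\,\frac{\mu_i(h)+\mu_{n-i}(h)}{2}.
$$
It remains to take the infimum over $h$. \qed

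\medskip

\noindent\emph{Proof of Theorem \ref{main}:}
Theorem \ref{index} with $a_0=\dots=a_n=1$ shows that
$$
\tau[f]=\min\{\mu(h)\ :\ h\ \text{is a Morse function and}\ \mu(h)\geq2\delta(f)\}.
$$
If $\mu(M)\geq2\delta(f)$, this minimum is $\mu(M)$. Otherwise $\delta(f)>0$, so
$n$ is odd. Then the Euler characteristic of $M^n$ vanishes, and hence $\mu(M)$ is
even. Any Morse function can be modified near a regular point so as to acquire
exactly two new nondegenerate critical points. Starting from a function with
$\mu(M)$ critical points, we thus reach one with exactly $2\delta(f)$. So in this
case the minimum is $2\delta(f)$. \qed

\medskip

\noindent\emph{Proof of Corollary \ref{fixed}:}
Since $\mu(M)\geq2$, by Theorem \ref{main} it is enough to find an immersion with
$\delta\leq1$. We may assume that $N=n+1$, that $n$ is odd and that $M^n$ is
orientable. In this case the normal degree can be changed by any even integer
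(cf.\ Milnor \cite{Mi}), as we now recall.

Let $f$ be an immersion with Gauss map $\nu$, and let $j\in\Z$. The clutching
function of $T\Sp^{n+1}$ is mapped by $\pi_n(SO(n+1))\to\pi_n(\Sp^n)=\Z$ to the
Euler number of $\Sp^{n+1}$, up to sign, and this number is $2$. Hence there is a
map $R\colon M^n\to SO(n+1)$ that is the identity outside a disc and represents on
that disc a class with image $2j$. After deforming $\nu$ to a map that is constant
on the disc, we see that $\deg(R\nu)=\deg\nu+2j$. By the Smale--Hirsch theorem,
$R\circ df$ is homotopic through monomorphisms to the differential of an immersion,
whose Gauss map is then homotopic to $R\nu$. A suitable choice of $j$ gives
$\delta\leq1$. \qed

\medskip

\noindent\emph{Proof of Corollary \ref{three}:}
A Heegaard splitting of genus $\gamma$ yields a Morse function with $2\gamma+2$
critical points. Conversely, let $h$ be a Morse function on $M^3$. After its
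handles are ordered by index, those of index $0$ and $1$ form one side of a
Heegaard splitting of genus $\mu_1(h)-\mu_0(h)+1$. Thus $\mu_1(h)\geq\gamma$. Since
the Euler characteristic vanishes, we obtain
$$
\mu(h)=2\big(\mu_1(h)+\mu_3(h)\big)\geq2\gamma+2.
$$
Hence $\mu(M)=2\gamma+2$, and Theorem \ref{main} applies. \qed

\end{document}
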